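# Approximating Spectral Sums Beyond Krylov Methods: Finite Spectra and Rational Approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Standard estimators of the trace of a matrix function multiply two costs: the number of random probes and the degree of a polynomial approximation. We show that this product can be avoided. If a symmetric matrix has $k$ distinct eigenvalues, of any multiplicities, then $N$ shifted linear systems can be solved to any accuracy with $2N+k$ matrix-vector products. We use this to determine the matrix-vector complexity of every spectral sum on every finite spectrum, up to a universal constant factor as the tolerance tends to zero. The complexity is governed by rational approximation, whereas that of Krylov methods is governed by polynomial approximation. For the log-determinant, the trace of the inverse, the Estrada index and non-even Schatten norms we obtain tight bounds at every tolerance, in which the two costs add. The gain over all block Krylov methods can be quadratic, so the quadratic overhead in the known reduction from adaptive algorithms to block Krylov methods is necessary. We also approximate the whole inverse of any nonsingular $d\times d$ matrix $B$ in $O(d\cdot{\tt nnz}(B))$ arithmetic operations. All results concern exact arithmetic.

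## 1 Introduction

Let $A\in\mathbb R^{d\times d}$ be symmetric, with eigenvalues $\lambda_1,\dots,\lambda_d$. We ask how many products $\mathbf v\mapsto A\mathbf v$ are needed to estimate the spectral sum
$$\Sigma_f(A)={\tt tr}\,f(A)=\sum_{i=1}^d f(\lambda_i).$$
Han, Malioutov, Avron and Shin [1] replace $f$ by a Chebyshev interpolant of degree $n$ and apply Hutchinson's estimator [2] with $m$ probes, at a cost of $mn$ products. Later work has improved both factors, but each probe still pays for its own Krylov sequence.

This has seemed unavoidable. Probes are independent, and when the eigenvalues have large multiplicities their Krylov spaces are almost orthogonal. Moreover, on randomly rotated inputs every algorithm with $q$ products can be simulated by a block Krylov method [7]. That simulation uses about $q^2$ products, and one might expect the loss to be an artifact of its proof. We show that it is not, and we identify the optimal algorithm.

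### 1.1 Contributions

We consider matrices whose eigenvalues lie in a set $S$ of $k$ points, with arbitrary multiplicities. The hard instances of [7, 9] are of this kind. We seek additive error $\varepsilon\sqrt d$, which is the error of Hutchinson's estimator with $\varepsilon^{-2}$ probes when $|f|\le1$.

**Many solves cost little more than one.** Algorithm 1 solves $N$ shifted systems with unrelated right-hand sides using $2N+k$ products (Theorem 4).

**The complexity of every spectral sum.** We define a seminorm $\nu(f)$ by matrix-valued rational interpolation. As $\varepsilon\to0$, the optimal number of products is $\Theta(\nu(f)^2/\varepsilon^2)$, with universal constants (Theorem 5). The lower bound holds for all adaptive randomized algorithms, even those given an oracle for shifted solves. Up to a factor $O(\log k)$,
$$\nu(f)\quad\text{equals}\quad\max_n\sqrt{n+1}\,R_n(f),$$
where $R_n$ is the error of best *rational* approximation of degree $n$ on $S$. Krylov methods obey the same law with best *polynomial* approximation in place of $R_n$ (Theorem 11).

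**The two costs add.** For the functions $\log x$, $1/x$, $e^x$ and $x^{p/2}$ ($p$ not even) studied in [1], the complexity on every $S$ and for every $\varepsilon$ is
$$\Theta\big(k+(\max_Sf-\min_Sf)^2/\varepsilon^2\big)$$
(Corollary 12). There are instances where this is $\Theta(k)$ and every Krylov method needs $\Omega(k^2)$ products (Corollary 13).

**Arbitrary spectra.** The inverse of any nonsingular matrix with $O(d)$ nonzero entries can be approximated in $O(d^2)$ arithmetic operations (Corollary 14). For any positive definite matrix, $N$ solves cost $3N$ products plus the cost of one solve to a higher accuracy (Theorem 15).

We work in exact arithmetic, the usual model for matrix-vector lower bounds. Algorithm 1 amplifies rounding errors exponentially in $N$. We claim no gain in floating point or in bit complexity, and none for spectra that fill an interval.

### 1.2 Related Work

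The estimator of [1], stochastic Lanczos quadrature [3] and the multilevel Chebyshev estimator of Hallman and Troester [4] are Krylov methods in the sense of Section 2.1. We borrow the multilevel allocation of probes from [4]. Hutch++ [5] reduces the number of probes for relative-error trace estimation. Rational approximations have been used before, for example by Aune et al. [6], with a separate iterative solve for each probe.

Chewi et al. [7] introduced the simulation by block Krylov methods, and Bakshi and Narayanan [8] applied it to low-rank approximation. The closest earlier result is due to Dereziński, Epperly and Meyer [9]. They prove that $\Omega(t)$ products are needed for $\Sigma_f$ when $f$ has no good polynomial approximation of degree $t$ on $S$. Musco et al. [10] obtain a related bound for spectral density estimation. Those bounds account for the degree but not for the number of probes. Our Lemma 8 refines the simulation of [7] by recording which inner products are used. The Gaussian approximation of Wishart matrices in Lemma 9 is well known [11].

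Algorithm 1 combines two old ideas. Certain Sylvester equations can be solved by computing one column from a polynomial system and the others by a recurrence; see Kreisselmeier [12] and the survey [13]. Perturbing a problem by a small parameter to make it cheaper is the idea behind border rank [14]. We have not found the resulting query bound in the literature. For exact sparse inversion over finite fields, Eberly et al. [15] and Casacuberta and Kyng [16] obtain $O(d^{2.28})$ and $O(d^{2.2131})$ operations. Our quadratic bound is for approximate inversion over the reals.

### 1.3 Organization

Section 2 fixes the model and collects tools. Section 3 gives the algorithms and the main theorem, Section 4 proves the lower bounds, and Section 5 treats applications.

## 2 Preliminaries

Throughout, $S=\{x_1,\dots,x_k\}\subset\mathbb R$ with $k\ge2$, and $f:S\to\mathbb R$ is not constant. We write $\|r\|_\infty=\max_S|r|$. The letters $c,C$ denote positive universal constants, which may change from line to line.

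### 2.1 The Query Model

Let $Q(f,S,\varepsilon)$ be the least $q$ with the following property. For every $d$, some randomized algorithm makes at most $q$ adaptive products and returns $\Gamma$ with
$$\Pr\big[\,|\Gamma-\Sigma_f(A)|\le\varepsilon\sqrt d\,\big]\ge2/3$$
for every symmetric $d\times d$ matrix $A$ with eigenvalues in $S$. Knowing $S$ is no real advantage: the Lanczos process from a Gaussian vector almost surely finds all distinct eigenvalues within $k$ products.

A *solve* is a query $(z,\mathbf v)\mapsto(A-z)^{-1}\mathbf v$, with $z\in\mathbb C\setminus S$ and $\mathbf v$ real.

A *Krylov method* with $q$ products first chooses, independently of $A$, a subspace $Z$ of dimension at most $q$. Each product either starts a chain $\mathbf v,A\mathbf v$ with $\mathbf v\in Z$, or extends an existing chain by one power of $A$. These choices may be adaptive, and the output is an arbitrary function of everything computed. Let $Q_{\rm K}(f,S,\varepsilon)$ be the complexity within this class.

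### 2.2 Rational Approximation

Let $R_n(f)$ be the infimum of $\|f-r\|_\infty$ over real rational functions $r$ of degree at most $n$ with no poles in $S$. Define $E_n(f)$ in the same way with polynomials. Both vanish for $n\ge k-1$. Put
$$\Lambda(f)=\sum_{n\ge0}\frac{R_n(f)}{\sqrt{n+1}},\qquad\text{so that}\qquad \Lambda(f)\le(1+\log k)\max_n\sqrt{n+1}\,R_n(f).$$
We use two classical theorems.

**Theorem 1** (Pekarskii [17]; see also [18, Chapter 10]). *Let $g$ be analytic in the unit disc with $g'$ in the Hardy space $H^1$. For every $n\ge0$ there is a rational function $\rho$ of degree at most $n$, with no poles in the closed disc, such that $\max_{|z|\le1}|g-\rho|\le C\|g'\|_{H^1}/(n+1)$.*

**Theorem 2** (Popov and Petrushev [19]). *A continuous convex function on a compact interval, bounded in absolute value by $1$, is uniformly within $C/(n+1)$ of a real rational function of degree at most $n$.*

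For a rational matrix function $\Theta$, let $\deg\Theta$ be the least $N$ for which
$$\Theta[x,y]:=\frac{\Theta(x)-\Theta(y)}{x-y}=F_1(x)F_2(y)$$
with $F_1$ having $N$ columns. Equivalently, $\deg\Theta$ is the dimension of the span of the functions $x\mapsto\Theta[x,y]\mathbf c$, as $y$ and $\mathbf c$ vary. This is the McMillan degree, and for scalar functions it is the usual degree.

The definition shows that degree is subadditive under sums, products and direct sums. It is unchanged by transposition and by Möbius substitutions. It is also unchanged by inversion, since $\Theta^{-1}[x,y]=-\Theta(x)^{-1}\Theta[x,y]\Theta(y)^{-1}$. If $\Theta$ has degree $N$ and is finite at infinity, the realization theorem [20] gives
$$\Theta(x)=\Theta_0+B_1(xI-T)^{-1}B_2,\tag{1}$$
where $T$ is $N\times N$ and its eigenvalues are the poles of $\Theta$.

Call $\Theta$ *admissible* if it is a real symmetric rational matrix function, of any size, with no poles in $S$. Write $M(\Theta)=\max_{x\in S}\|\Theta(x)\|_F$, and define
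$$\nu(f)=\inf\Big\{\sqrt{\deg\Theta}\;M(\Theta):\ \Theta\text{ admissible},\ f-{\tt tr}\,\Theta\text{ constant on }S\Big\}.$$

**Lemma 3.** *$\nu$ is a finite seminorm on $\mathbb R^S$, and hence is continuous.*

**Proof.** Interpolation gives finiteness, and homogeneity is clear. Let $\Theta_1,\Theta_2$ have degrees $N_i\ge1$ and norms $M_i=M(\Theta_i)>0$; a summand that is constant on $S$ can be dropped. Form the direct sum of $s_1$ copies of $\Theta_1/s_1$ and $s_2$ copies of $\Theta_2/s_2$. Its trace is ${\tt tr}\,\Theta_1+{\tt tr}\,\Theta_2$, and its degree times its squared norm is at most
$$(s_1N_1+s_2N_2)(M_1^2/s_1+M_2^2/s_2).$$
The infimum of this over positive integers $s_1,s_2$ is $(\sqrt{N_1}M_1+\sqrt{N_2}M_2)^2$. ∎

### 2.3 Stochastic Trace Estimation with a Matrix Function

Let $\Theta$ be admissible of size $s\times s$, and let $G=[\mathbf g_1,\dots,\mathbf g_s]$ be a $d\times s$ standard Gaussian matrix. Put
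$$\Gamma_\Theta=\sum_{a,b}\mathbf g_a^\top\Theta_{ab}(A)\,\mathbf g_b .$$
In an eigenbasis of $A$, this is a sum of independent Gaussian quadratic forms with matrices $\Theta(\lambda_i)$. Therefore
$$\mathbf E\,\Gamma_\Theta=\sum_i{\tt tr}\,\Theta(\lambda_i),\qquad\mathbf{Var}\,\Gamma_\Theta\le2d\,M(\Theta)^2.\tag{2}$$
Hutchinson's estimator with Gaussian probes is the case $\Theta=(p/s)I_s$.

## 3 Approximating Spectral Sums

### 3.1 Algorithm Description

To solve the systems $(A-z_j)\mathbf w_j=\mathbf b_j$, we couple each one weakly to the next:
$$(A-z_j)\mathbf w_j=\mathbf b_j+\delta\,\mathbf w_{j+1}\quad(1\le j\le N),\qquad\mathbf w_{N+1}=0.\tag{3}$$
Once $\mathbf w_j$ is known exactly, a single product gives $\mathbf w_{j+1}$. The first vector $\mathbf w_1$ can be found from one Krylov space.

> **Algorithm 1** (Chained shifted solves)
>
> **Input:** symmetric $A$, shifts $z_1,\dots,z_N$, vectors $\mathbf b_1,\dots,\mathbf b_N$, and $\delta>0$.
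>
> 1. Set $\mathbf y_1=\mathbf b_1$, and $\mathbf y_j=(A-z_j)\mathbf y_{j-1}+\delta^{j-1}\mathbf b_j$ for $j=2,\dots,N$.
> 2. Run the Lanczos process from $\mathbf y_N$ until it terminates, obtaining $AV=VT$ with $T$ tridiagonal. Set $\mathbf w_1=\|\mathbf y_N\|\,V\prod_j(T-z_j)^{-1}\mathbf e_1$, or $\mathbf w_1=0$ if $\mathbf y_N=0$.
> 3. Set $\mathbf w_{j+1}=\big((A-z_j)\mathbf w_j-\mathbf b_j\big)/\delta$ for $j=1,\dots,N-1$.
>
> **Output:** $\mathbf w_1,\dots,\mathbf w_N$.

> **Algorithm 2** (Spectral sum approximation)
>
> **Input:** $A$, and an admissible $\Theta$ of degree $N$ with $f=c_0+{\tt tr}\,\Theta$ on $S$.
>
> 1. Draw the Gaussian matrix $G$.
> 2. Approximate $\Theta$ on $S$ by $\Theta_0+\sum_{j=1}^N\alpha_j\beta_j^\top/(x-z_j)$, with complex vectors $\alpha_j,\beta_j$ and $z_j\notin S$.
> 3. Use Algorithm 1 to compute $\mathbf w_j\approx(A-z_j)^{-1}G\beta_j$.
>
> **Output:** the real part of $c_0d+{\tt tr}(\Theta_0G^\top G)+\sum_j(G\alpha_j)^\top\mathbf w_j$.

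### 3.2 Analysis

**Theorem 4.** *Let $A$ be symmetric with at most $k$ distinct eigenvalues. Let each $z_j\in\mathbb C$ be at distance at least $\eta$ from them, and let $\|\mathbf b_j\|\le1$ and $0<\delta\le\eta/2$. Then Algorithm 1 returns vectors with*
$$\|\mathbf w_j-(A-z_j)^{-1}\mathbf b_j\|\le2\delta/\eta^2\qquad(1\le j\le N).$$
*It uses at most $2N+k$ products and $O((N+k)d)$ further operations. For complex data, each product counts as two real ones.*

The cost does not depend on $\delta$, so any accuracy is available.

**Proof.** Let $(\mathbf w_j)$ denote the solution of (3). Backward induction gives $\|\mathbf w_j\|\le2/\eta$, and the error bound then follows from (3). Forward induction gives
$$\prod_{i\le j}(A-z_i)\,\mathbf w_1=\mathbf y_j+\delta^j\mathbf w_{j+1}.$$
Taking $j=N$ shows that $\mathbf w_1=\prod_j(A-z_j)^{-1}\mathbf y_N$.

The Krylov space of $\mathbf y_N$ is invariant and has dimension at most $k$. So Step 2 computes this vector exactly, with at most $k$ products and $N$ tridiagonal solves. Step 3 is (3) rearranged. Steps 1 and 3 use $N-1$ products each. ∎

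Our main result is the following.

**Theorem 5.** *For every finite $S$, every nonconstant $f:S\to\mathbb R$ and every $\varepsilon>0$:*

**(a)** *There is a number $C_{f,S}$, independent of $\varepsilon$, such that*
$$c\,\frac{\nu(f)^2}{\varepsilon^2}\le Q(f,S,\varepsilon)\le C\,\frac{\nu(f)^2}{\varepsilon^2}+C_{f,S}.$$
*The lower bound holds even if solves are allowed. More precisely, $q$ products and solves leave an error of at least $c\,\nu(f)\sqrt{d/q}$ in every dimension $d\ge Ck^2q^3$.*

**(b)** $\ c\max_n\sqrt{n+1}\,R_n(f)\le\nu(f)\le C\Lambda(f)$.

**(c)** $\ Q(f,S,\varepsilon)\le C\big(k+\Lambda(f)^2/\varepsilon^2\big)$.

We prove the lower bound in (a) in Section 4. The rest follows from two lemmas.

**Lemma 6.** *If $M(\Theta)^2\le\varepsilon^2/8$, then Algorithm 2 has error at most $\varepsilon\sqrt d$ with probability at least $2/3$, using at most $4N+2k$ real products.*

**Proof.** Step 2 can be done to any accuracy. For small $\xi\ne0$, the function $\Theta(x/(1+\xi x))$ has degree $N$, is finite at infinity, and is close to $\Theta$ on $S$. Write it in the form (1), perturb $T$ slightly to make it diagonalizable, and diagonalize.

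After drawing $G$, choose the accuracies in Steps 2 and 3 so that the output is within $0.1\,\varepsilon\sqrt d$ of $c_0d+\Gamma_\Theta$. By (2), this last quantity has mean $\Sigma_f(A)$ and variance at most $\varepsilon^2d/4$. Chebyshev's inequality bounds the probability of a deviation above $0.9\,\varepsilon\sqrt d$ by $0.25/0.81<1/3$. Theorem 4 gives the cost. ∎

The next lemma shows that the trace of a rational matrix function of small norm is close to a scalar rational function of much lower degree. The link between nuclear Hankel operators and smoothness that it uses is due to Peller [21].

**Lemma 7.** *If $\Theta$ is admissible of degree $N$, then $R_n({\tt tr}\,\Theta)\le C\sqrt{N/(n+1)}\;M(\Theta)$ for all $n\ge0$.*

**Proof.** Assume $N\ge1$ and $M=M(\Theta)>0$, since otherwise the claim is trivial. For $t>0$, put
$$\Phi=t^2\Theta(t^2+\Theta^2)^{-1}=\tfrac{t^2}{2}\big[(\Theta+it)^{-1}+(\Theta-it)^{-1}\big].$$
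Then $\deg\Phi\le2N$, and $\|\Phi(x)\|_2\le t/2$ on the whole real line. Since $|\theta|^3/(t^2+\theta^2)\le\theta^2/(2t)$ for real $\theta$,
$$\|{\tt tr}\,\Theta-{\tt tr}\,\Phi\|_\infty\le M^2/(2t).\tag{4}$$

Substitute $x=i(1+z)/(1-z)$, which maps the unit circle onto the extended real line. As a function of $z$, $\Phi$ is rational and bounded on the circle, so it has a Laurent series $\sum_j\Phi_jz^j$ there. The block Hankel matrix $\mathcal H=(\Phi_{j+l+1})_{j,l\ge0}$ has norm at most $t/2$. Its $(j,l)$ block is the coefficient of $z^jw^l$ in $\Phi[z,w]$, so its rank is at most $2N$. Hence
$$\mathcal H=\sum_a s_a\mathbf u_a\mathbf v_a^\top$$
with unit vectors $\mathbf u_a,\mathbf v_a$, numbers $s_a\ge0$, and $\sum_as_a\le Nt$.

Regard $\mathbf u_a,\mathbf v_a$ as the Taylor coefficients of vector functions of unit norm in $H^2$. Put $g(z)=\sum_{j\ge1}({\tt tr}\,\Phi_j)z^j$. Then
$$g'(z)=\sum_{j,l\ge0}({\tt tr}\,\Phi_{j+l+1})z^{j+l}=\sum_as_a\,\mathbf v_a(z)^\top\mathbf u_a(z).$$
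By Cauchy–Schwarz, $\|g'\|_{H^1}\le Nt$.

On the circle, ${\tt tr}\,\Phi$ is real and equals ${\tt tr}\,\Phi_0+2\,{\rm Re}\,g$. Take $\rho$ from Theorem 1. As a function of real $x$, ${\rm Re}\,\rho$ is a real rational function of degree at most $2n$ with no real poles. With (4), this gives
$$R_{2n+1}({\tt tr}\,\Theta)\le R_{2n}({\tt tr}\,\Theta)\le\frac{CNt}{n+1}+\frac{M^2}{2t}.$$
Choose $t=M\sqrt{(n+1)/N}$. ∎

**Proof of Theorem 5, except the lower bound in (a).** Lemma 7 gives the first inequality in (b). In particular, $\nu(f)>0$.

For the upper bound in (a), fix $\Theta$ in the definition of $\nu(f)$ with $\deg\Theta\cdot M(\Theta)^2\le2\nu(f)^2$. Apply Lemma 6 to the direct sum of $s=\lceil8M(\Theta)^2/\varepsilon^2\rceil$ copies of $\Theta/s$. Its degree is at most $16\nu(f)^2/\varepsilon^2+\deg\Theta$.

Now let $J$ be the least integer with $2^J\ge k$. For $0\le j<J$, choose $\rho_j$ of degree less than $2^j$ with error arbitrarily close to $R_{2^j-1}(f)$. Let $\rho_J$ be the polynomial interpolant of $f$ on $S$. Put $r_j=\rho_j-\rho_{j-1}$ for $1\le j\le J$. Then $f=\rho_0+\sum_jr_j$ on $S$, with $\rho_0$ constant and $\deg r_j\le2^{j+1}$. Up to an arbitrarily small slack, $\|r_j\|_\infty\le2R_{2^{j-1}-1}(f)$. Since $R_n$ is nonincreasing,
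$$B:=\sum_j2^{j/2}\|r_j\|_\infty\le C\Lambda(f).$$
Lemma 3 now gives $\nu(f)\le\sqrt2B$, which completes (b).

For (c), set
$$s_j=1+\big\lfloor8B\,2^{-j/2}\|r_j\|_\infty/\varepsilon^2\big\rfloor,\qquad\Theta=\bigoplus_j(r_j/s_j)I_{s_j}.\tag{5}$$
Then $M(\Theta)^2\le\sum_j\|r_j\|_\infty^2/s_j\le\varepsilon^2/8$ and $\deg\Theta\le\sum_j2^{j+1}s_j\le8k+16B^2/\varepsilon^2$. Apply Lemma 6. ∎

## 4 Lower Bounds

### 4.1 Reduction to Measurements of Wishart Matrices

Fix $q\ge1$ and multiplicities $m=(m_1,\dots,m_k)$ with sum $d>3q$. Let $D$ be the diagonal matrix with these multiplicities, and let $A=UDU^\top$ with $U$ Haar distributed.

Let $G=[\mathbf g_1,\dots,\mathbf g_q]$ be a $d\times q$ standard Gaussian matrix, and let $G_i$ consist of the $m_i$ rows belonging to $x_i$. The matrices $W_i=G_i^\top G_i$ are independent Wishart matrices. For a symmetric $q\times q$ matrix function $\Theta$, call $\sum_i{\tt tr}(\Theta(x_i)W_i)$ the *measurement* by $\Theta$.

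**Lemma 8.** *For every algorithm with $q$ products and solves there is a randomized procedure, independent of $m$, that makes adaptive measurements and whose output has the law of the algorithm's output on $A$. In each run there is a real rational matrix $P$ with $q$ rows such that every measurement is by some $PHP^\top$ with $H$ constant and symmetric. Moreover:*

1. *$\deg P\le2q$.*
2. *If there are no solves, the entries of $P$ are polynomials of degree at most $q$.*
3. *For a Krylov method, the columns of $P$ have the form $x^j\mathbf c_a$, where $\mathbf c_a$ is constant, $0\le j\le\ell_a$, and $\sum_a\ell_a\le q$.*

**Proof.** For a column $p$ of $q$ rational functions, write $[p]=\sum_ap_a(D)\mathbf g_a$. Then
$$\langle[p],[\tilde p]\rangle=\sum_ip(x_i)^\top W_i\,\tilde p(x_i),$$
which is the measurement by the symmetric part of $p\tilde p^\top$.

We reveal $U$ gradually. At each time $U^\top$ has been revealed on a subspace $L$. Given the past, it is a uniformly random isometry from $L^\perp$ onto $L'^\perp$, where $L'=U^\top L$. The procedure stores an orthonormal basis of $L$. For each basis vector $\mathbf u$ it also stores a real linear combination $p$ of the columns of $P$ with $U^\top\mathbf u=[p]$. Initially $L=0$ and $P=I_q$.

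Let $\mathbf v$ be the next query. If $\mathbf v\notin L$, let $\mathbf u$ be its normalized component orthogonal to $L$. The vector $U^\top\mathbf u$ is uniform on the unit sphere of $L'^\perp$. We may therefore take it to be the normalized projection onto $L'^\perp$ of the first unused column of $G$. Add $\mathbf u$ to $L$. Now $U^\top\mathbf v=[p]$ for a known $p$.

The answer is $U[\varphi p]$, where $\varphi(x)=x$ for a product. For a solve, treat the real and imaginary parts $\varphi$ of $1/(x-z)$ in turn. Append $\varphi p$ to $P$. If $[\varphi p]\notin L'$, then $U$ maps its normalized component orthogonal to $L'$ to a uniform unit vector of $L^\perp$. The procedure draws that vector with its own coins and adds it to $L$. It can then return the answer. All coefficients in these steps are determined by inner products of vectors $[p]$ with $p$ in the span of the columns of $P$.

Property 2 is immediate. For property 1, use
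$$(\varphi p)[x,y]=\varphi[x,y]\,p(x)+\varphi(y)\,p[x,y].$$
For each query, the functions $x\mapsto\varphi[x,y]$ lie in a space of dimension at most two. So each query raises $\deg P$ by at most two. For property 3, reveal $U^\top$ on $Z$ before the first product. Every vector of $Z$ is then represented by a constant $p$. ∎

### 4.2 A Two-Point Bound

For $\sigma,\mu\in\mathbb R^k$, write $\sigma(g)=\sum_i\sigma_ig(x_i)$ and $\|\Theta\|_\mu^2=\sum_i\mu_i\|\Theta(x_i)\|_F^2$.

**Lemma 9.** *Consider an algorithm with $q$ queries and error at most $\Delta$, with probability at least $2/3$ on every input. Let $\mu$ be a probability vector and $K\ge1$. Let $\sigma$ satisfy $\sigma(1)=0$, $\sigma_i^2\le K\mu_i$ for all $i$, and*
$$|\sigma({\tt tr}\,\Theta)|\le\|\Theta\|_\mu\tag{6}$$
*for every $\Theta=PHP^\top$ that Lemma 8 allows for this algorithm. If $d\ge CKk^2q^3$, then*
$$\Delta\ge\sqrt d\,\sigma(f)/20-kR_0(f)/2.$$

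**Proof.** Choose integers $m_i$ with sum $d$ and integers $h_i$ with sum $0$ such that
$$|m_i-d(\mu_i+1/k)/2|\le1,\qquad|h_i-\sqrt d\,\sigma_i/10|\le1.$$
Then $m_i\ge d(\mu_i+1/k)/4$ and $\sum_i(h_i/m_i)^2\le12Kk^2/d$. We compare the multiplicities $m$ and $m+h$. Their spectral sums differ by at least $\sqrt d\,\sigma(f)/10-kR_0(f)$, because the rounding errors in $h$ sum to zero. It therefore suffices to show that the two output laws are at total variation distance less than $1/3$.

*Gaussian approximation.* For $n\ge2q$, a $q\times q$ Wishart matrix with $n$ degrees of freedom has entropy
$$\tfrac{q(q+1)}2\log2+\tfrac{q(q-1)}4\log\pi+\sum_{j=0}^{q-1}\Big[\log\Gamma\big(\tfrac{n-j}2\big)-\tfrac{n-q-1}2\,\psi\big(\tfrac{n-j}2\big)+\tfrac n2\Big],$$
where $\psi$ is the digamma function. By Stirling's formula this equals
$$\tfrac{q(q+1)}4\log(2\pi en)+\tfrac q2\log2+O(q^3/n).$$
The first two terms are the entropy of $nI+\sqrt{2n}\,X$, where $X$ is a standard Gaussian symmetric matrix for the Frobenius inner product. This Gaussian has the same mean and covariance as the Wishart matrix. So the Kullback–Leibler divergence of the Wishart matrix from it is $O(q^3/n)$.

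Changing the variance parameter from $m_i+h_i$ to $m_i$ costs a divergence of $O(q^2h_i^2/m_i^2)$. Sum these bounds over $i$ and apply Pinsker's inequality. At a total cost of at most $1/10$ in total variation, we may replace the two hypotheses by
$$W_i=m_iI+\sqrt{2m_i}\,X_i\qquad\text{and}\qquad W_i=(m_i+h_i)I+\sqrt{2m_i}\,X_i.$$
If its measurements are inconsistent with a Gram matrix, the procedure stops with an arbitrary output.

*Adaptive measurements.* The procedure now observes linear functionals of a standard Gaussian vector whose mean is either $0$ or $\theta=(h_iI/\sqrt{2m_i})_i$. Orthonormalize these functionals in the order they are chosen. By the chain rule, the divergence between the two transcripts is $\frac12\mathbf E\|\Pi\theta\|^2$, where $\Pi$ projects onto their span.

In each run the functions $PHP^\top$ form a linear space. With the supremum taken over that space,
$$\|\Pi\theta\|\le\sup_\Theta\frac{|\sum_ih_i\,{\tt tr}\,\Theta(x_i)|}{\big(2\sum_im_i\|\Theta(x_i)\|_F^2\big)^{1/2}}.$$
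By (6) and Cauchy–Schwarz, the numerator is at most
$$\frac{\sqrt d}{10}\|\Theta\|_\mu+\sqrt q\sum_i\|\Theta(x_i)\|_F\le\Big(\frac15+2k\sqrt{q/d}\Big)\Big(\sum_im_i\|\Theta(x_i)\|_F^2\Big)^{1/2}.$$
So $\|\Pi\theta\|\le1/5$ in every run, and Pinsker's inequality contributes at most a further $1/10$. The total is $1/5<1/3$. ∎

We first recover a degree bound of the kind proved in [9].

**Corollary 10.** *If $E_n(f)>0$, then $Q(f,S,\varepsilon)\ge(n+1)/2$ for every $\varepsilon$.*

**Proof.** Suppose $q$ products suffice and $2q\le n$. Since $f$ is not constant, $q\ge1$. Every ${\tt tr}(PHP^\top)$ is a polynomial of degree at most $n$. There is a $\sigma$ that annihilates these polynomials and has $\sigma(f)>20\varepsilon$. Apply Lemma 9 with uniform $\mu$ and a suitable $K$, and let $d\to\infty$ to obtain a contradiction. ∎

### 4.3 General Algorithms

**Proof of the lower bound in Theorem 5(a).** Put $N=4q$. By Lemma 8, every $PHP^\top$ is admissible of degree at most $N$.

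Let $\mathcal C\subset\mathbb R^S\times\mathbb R^S$ be the closed convex hull of the pairs $(c_0+{\tt tr}\,\Theta,\,u)$. Here $c_0\in\mathbb R$, $\Theta$ is admissible of degree at most $N$, and $u\ge\|\Theta\|_F^2$ pointwise. We claim that
$$\nu(g)^2\le N\max_Su\qquad\text{for all }(g,u)\in\mathcal C.$$
If $(g,u)$ is the average of $L$ such pairs, consider $\bigoplus_l\Theta_l/L$. Its trace is $g$ up to a constant, its degree is at most $LN$, and its squared Frobenius norm is at most $u/L$ pointwise. This proves the claim for averages. They are dense in $\mathcal C$, and $\nu$ is continuous, so the claim follows.

Put $\gamma=\nu(f)/(2\sqrt N)$. By the claim, $(f,\gamma^2)\notin\mathcal C$. Strict separation gives $\sigma,\mu,\beta$ with
$$\sigma(g)-\mu(u)\le\beta<\sigma(f)-\gamma^2\mu(1)\qquad\text{for all }(g,u)\in\mathcal C.$$
Since $c_0$ is free, $u$ can be increased, and $(0,0)\in\mathcal C$, we have $\sigma(1)=0$, $\mu\ge0$ and $\beta\ge0$. After a slight increase we may assume $\beta>0$ and $\mu>0$.

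Apply the left inequality to $t\Theta$ and optimize over $t\in\mathbb R$. This gives $|\sigma({\tt tr}\,\Theta)|\le2\sqrt\beta\,\|\Theta\|_\mu$. The right inequality gives $\sigma(f)\ge2\gamma\sqrt{\beta\mu(1)}$. Divide $\sigma$ by $2\sqrt{\beta\mu(1)}$ and $\mu$ by $\mu(1)$. Now $\sigma(f)\ge\gamma$, and (6) holds for all admissible $\Theta$ of degree at most $N$.

Taking $\Theta=\eta/(x-x_i+\eta)$ and letting $\eta\to0$ gives $\sigma_i^2\le\mu_i$. Lemma 9 with $K=1$ yields
$$\Delta\ge\frac{\nu(f)}{80}\sqrt{d/q}-\frac{kR_0(f)}2.$$
By part (b), $R_0(f)\le C\nu(f)$. So the first term dominates when $d\ge Ck^2q^3$. ∎

### 4.4 Krylov Methods

**Theorem 11.** *For every $S$, $f$ and $\varepsilon$,*
$$\frac c{\varepsilon^2}\max_n\,(n+1)E_n(f)^2\le Q_{\rm K}(f,S,\varepsilon)\le Ck+\frac C{\varepsilon^2}\Big(\sum_n\frac{E_n(f)}{\sqrt{n+1}}\Big)^2.$$

**Proof.** For the upper bound, use (5) with polynomials $\rho_j$. Each diagonal entry is evaluated by one chain of length at most $2^j$. This is the multilevel estimator of [4].

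For the lower bound, let $q=Q_{\rm K}$ and suppose $E_n(f)>0$. By Corollary 10, $2q\ge n+1$. Linear programming duality gives a vector $\tau$ that annihilates polynomials of degree at most $n$, with $\sum_i|\tau_i|=1$ and $\tau(f)=E_n(f)$. Put $\mu_i=|\tau_i|$.

For $P$ as in property 3 of Lemma 8, let $\Pi$ project onto the span of those $\mathbf c_a$ with $2\ell_a\ge n+1$. Its rank is at most $2q/(n+1)$, and $(I-\Pi)P$ has entries of degree at most $n/2$. For $\Theta=PHP^\top$, the functional $\tau$ therefore annihilates ${\tt tr}((I-\Pi)\Theta(I-\Pi))$. Hence
$$|\tau({\tt tr}\,\Theta)|=|\tau({\tt tr}\,\Pi\Theta\Pi)|\le\sqrt{2q/(n+1)}\,\|\Theta\|_\mu.$$
Apply Lemma 9 with $\sigma=\tau\sqrt{(n+1)/(2q)}$ and $K=1$. Letting $d\to\infty$ gives $q\ge(n+1)E_n(f)^2/(800\varepsilon^2)$. ∎

## 5 Applications

### 5.1 Log-determinant, Trace of the Inverse, Estrada Index and Schatten Norms

**Corollary 12.** *Let $f$ be convex or concave on an interval containing $S$, and put $\omega=\max_Sf-\min_Sf$. Then*
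$$c\,\omega^2/\varepsilon^2\le Q(f,S,\varepsilon)\le C(k+\omega^2/\varepsilon^2).$$
*Moreover, $Q(f,S,\varepsilon)=\Theta(k+\omega^2/\varepsilon^2)$ for $f=e^x$. The same holds when $S\subset(0,\infty)$ and $f$ is $\log x$, $1/x$, or $x^{p/2}$ with $p\ge1$ not an even integer.*

For example, let $A$ be positive definite with condition number $\kappa$ and $k$ distinct eigenvalues. Then $O(k+d\log^2\kappa/\Delta^2)$ products give $\log\det A$ within $\Delta$. Apart from the additive $k$, this is the cost of Hutchinson's estimator with direct access to $\log A$.

**Proof.** Apply Theorem 2 to the piecewise linear interpolant of $f$ on $S$, after a shift and scaling. This gives $R_n(f)\le C\omega/(n+1)$, so $\Lambda(f)\le C\omega$. Also $R_0(f)=\omega/2$. Theorem 5 gives both bounds.

For the listed functions, $f^{(k-1)}$ has no zeros on the convex hull of $S$. The divided difference $f[x_1,\dots,x_k]$ is therefore nonzero, so $E_{k-2}(f)>0$. Corollary 10 gives $Q\ge(k-1)/2$. ∎

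### 5.2 A Quadratic Separation from Krylov Methods

Let $k$ be a positive multiple of $4$, and put $\rho=1-1/k$ and $x(\theta)=|1-\rho e^{i\theta}|^2$. Let
$$S_k=\{x(\pi j/k):0\le j\le k\}.$$
This is a set of $k+1$ Chebyshev points, with minimum $k^{-2}$ and maximum below $4$.

**Corollary 13.** *On $S_k$, for every $\varepsilon>0$:*

| $f$ | $Q$ | $Q_{\rm K}$ |
|---|---|---|
| $k^{-2}/x$ | $\Theta(k+\varepsilon^{-2})$ | $\Omega(k\,\varepsilon^{-2})$ |
| $\log x$ | $\Theta(k+\varepsilon^{-2}\log^2k)$ | $\Omega(k\,\varepsilon^{-2})$ |

At $\varepsilon=k^{-1/2}$, the first row reads $\Theta(k)$ against $\Omega(k^2)$. The lower bound is proved on randomly rotated inputs. Hence the $O(q^2)$ overhead in the simulation of [7] is optimal, even if chain lengths are chosen adaptively.

**Proof.** Corollary 12 gives $Q$. By Theorem 11, it remains to show that $E_{k/2}(f)\ge1/32$.

The Fourier coefficients of $k^{-2}/x(\theta)$ are $\rho^{|l|}/(k(1+\rho))$. Those of $-\log x(\theta)$ are $\rho^{|l|}/|l|$ for $l\ne0$, and $0$ for $l=0$. In both cases they are nonnegative, and they are at least $1/(8k)$ for $1\le l\le k$.

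Let $F(\theta)=\sum_{|l|<k/4}(1-4|l|/k)e^{il\theta}\ge0$ be the Fejér kernel, and let $\theta_j=\pi j/k$. Define
$$\mathcal L(g)=\frac1{2k}\sum_{j=0}^{2k-1}g(x(\theta_j))\,F(\theta_j)\,e^{-3ik\theta_j/4}.$$
Then $|\mathcal L(g)|\le\|g\|_\infty$. The functional $\mathcal L$ is a nonnegative combination of those Fourier coefficients of $g(x(\theta))$ whose index lies in $(k/2,k)$ modulo $2k$. The weights on $(k/2,k)$ sum to $k/4$. So $\mathcal L$ annihilates polynomials of degree at most $k/2$, and $|\mathcal L(f)|\ge1/32$. ∎

### 5.3 The Inverse of a Sparse Matrix

The last two results need no multiple eigenvalues.

**Corollary 14.** *Let $B\in\mathbb R^{d\times d}$ be nonsingular, and let a positive lower bound on its smallest singular value be given. For any $\varepsilon>0$, all entries of $B^{-1}$ can be computed within $\varepsilon$ using $O(d)$ products with $B$ and $B^\top$ and $O(d^2)$ further operations. The total is $O(d\cdot{\tt nnz}(B))$ arithmetic operations, independently of $\varepsilon$ and of the condition number.*

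**Proof.** Scale $B$ so that $\|B\|_2\le1$. Apply Theorem 4 to $A=B^\top B$ with $N=k=d$, $z_j=0$, $\mathbf b_j=B^\top\mathbf e_j$ and $\delta$ small enough. Then $A^{-1}\mathbf b_j=B^{-1}\mathbf e_j$. Square roots are avoided by leaving the Lanczos vectors unnormalized. ∎

### 5.4 Linear Systems with an Arbitrary Spectrum

**Theorem 15.** *Let $A$ be symmetric with eigenvalues in $[1/\kappa,1]$, let $0<\varepsilon<1$, and let $\|\mathbf b_j\|\le1$ for $1\le j\le N$. Suppose some real polynomial $u$ of degree at most $m$ has $u(0)=1$ and*
$$|u|\le\tau:=\big(\varepsilon/(8m\kappa^4)\big)^N\quad\text{on the spectrum of }A.$$
*Then all the vectors $A^{-1}\mathbf b_j$ can be computed within $\varepsilon$ using $m+3N$ products.*

The hypothesis is the standard condition under which $m$ steps of MINRES solve one system to residual $\tau$. It holds with $m=k$ if the spectrum lies within $\tau\kappa^{-k}$ of $k$ points of $[1/\kappa,1]$. So the saving persists for sufficiently narrow clusters.

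**Proof.** Run Algorithm 1 with $z_j=0$ and $\delta=\varepsilon/(4\kappa^2)$, changing only Step 2. There, take the vector $\widetilde{\mathbf w}_1\in{\rm span}\{A^j\mathbf y_N:j<m\}$ that minimizes $\|A^N\widetilde{\mathbf w}_1-\mathbf y_N\|$. This step needs at most $m+N-1$ products.

We may assume that all zeros of $u$ have modulus at least $1/\kappa$. Indeed, moving a smaller zero to $1/\kappa$, while keeping $u(0)=1$, does not increase $|u|$ on $[1/\kappa,1]$. The $j$-th Taylor coefficient of $1/u$ at $0$ is then at most $(m\kappa)^j$ in absolute value.

Multiply $u$ by the Taylor polynomial of $1/u$ of degree $N-1$. The result has the form $1-x^Np(x)$ with $\deg p<m$, and it is bounded by $\tau(2m\kappa)^{N-1}$ on the spectrum. Since $\|\mathbf y_N\|\le2$, the minimizer satisfies
$$\|\widetilde{\mathbf w}_1-\mathbf w_1\|\le2\kappa^N\tau(2m\kappa)^{N-1},$$
where $(\mathbf w_j)$ solves (3). Step 3 multiplies this error by at most $\delta^{-(N-1)}$. So every computed vector is within $2\kappa\tau(8m\kappa^4/\varepsilon)^{N-1}\le\varepsilon/4$ of $\mathbf w_j$. As in Theorem 4, $\|\mathbf w_j-A^{-1}\mathbf b_j\|\le2\delta\kappa^2=\varepsilon/2$. ∎

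## 6 Conclusion

On a finite spectrum, a shifted solve costs a constant number of products once $O(k)$ products have been spent. As a result, the complexity of a spectral sum is set by rational approximation, and Krylov methods can lose a quadratic factor.

Three questions remain open here. The first is the complexity for general compact spectra, where Theorem 15 gives only an upper bound for linear systems. The second is whether the lower bounds hold in dimensions below $k^2q^3$. The third is how much of the saving survives when each product is computed to bounded precision.
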